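\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Proposition}[Lemma]{Proposition}
\newtheorem{Theorem}[Lemma]{Theorem}
\newtheorem{Corollary}[Lemma]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[Lemma]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[Lemma]{Remark}

\newcommand{\E}{\mathbb{E}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Pone}{\mathbf{P}^1}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\NN}{\mathcal{N}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\XX}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dGH}{d_{\mathrm{GH}}}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\SL}{SL}

\begin{document}

\title{Hearing the shape of a large random tree}
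\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Schwenk showed that almost every tree shares its adjacency spectrum with a non-isomorphic tree. We prove two converses for the uniform random labeled tree on $n$ vertices.

First, the spectrum determines the large-scale geometry. Two uniform trees that are coupled to have the same spectrum lie at Gromov--Hausdorff distance $o(\sqrt n)$. Thus the continuum random tree that arises in the scaling limit can be recovered from the eigenvalues.

Second, Schwenk's construction accounts for all cospectrality on the exponential scale. The proportion of trees that share the spectrum of a typical tree is $e^{-(h+o(1))n}$ for a constant $h>0$, and exchanges of limbs of bounded size already produce this proportion up to a factor $e^{\eps n}$.

The proofs are arithmetic. We evaluate the characteristic polynomial at a few integers and read the tree from the prime factors of the results.
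\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The question of how much of a graph can be read from its eigenvalues is the discrete counterpart of Kac's question about drums \cite{Kac66}. Haemers' conjecture asserts that almost all graphs are determined by their adjacency spectra; see \cite{vDH03,KK24}, and see \cite{Xia26} for the case in which the spectrum of the complement is also given. For trees the opposite is true. Schwenk \cite{Sch73} found two small rooted trees, one of which may replace the other inside any larger tree without changing the spectrum, and he showed that almost every tree contains one of them. The construction was extended to other matrices and families of trees in \cite{BM93,ME}.

Bhamidi, Evans and Sen \cite{BES12} studied the spectra of random trees through the local structure around a typical vertex. For many ensembles they proved that Schwenk's conclusion holds and that the empirical spectral distribution has a deterministic limit. Both results say that the spectrum loses information, and they leave open how much is lost. The uniform random tree has a random shape on the scale $\sqrt n$, described by Aldous' continuum random tree \cite{Ald93}, and the limiting spectral distribution retains no trace of that shape. Schwenk's exchanges do not disturb it, but there might be many other ways to be cospectral.

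We show that the full list of eigenvalues does determine the shape. We also show that exchanges of small limbs give the correct exponential order for the number of trees with a given typical spectrum. We know of no earlier result that controls cospectral mates of a random tree without assuming how they are constructed. The closest work we are aware of is that of Van de Berg and Van Werde \cite{VV26}. They propose that pendant trees are the only source of cospectrality in sparse random graphs, and they rule out switchings of bounded size on the $2$-core. The analogue of our first theorem for Liouville quantum gravity is posed in \cite[Problem 4.1]{Ber25}.

Our starting point is that a star with $x^2$ leaves has the integer eigenvalue $x$. If such a star hangs from a vertex, then the value at $x$ of the characteristic polynomial factors into integers belonging to the different sides of that vertex. This is a relative of the mechanism that produces atoms in \cite{BES12}. We prove that the integers which matter have few prime factors, so that very little extra information is needed to pick them out. We then prove that they encode nearly all the spectral data of the corresponding parts of the tree.

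Two cospectral trees produce the same primes, and each prime has a location in both trees. This lets us vary a small part of one tree while varying only a small part of the other. The interaction between two such variations vanishes at infinity to an order that records the distance between them, and so distances in the two trees must agree.

Several ingredients have antecedents. The main external input is Helfgott's growth theorem for $\SL_2(\F_p)$ \cite{Hel08}, and its use to control prime factors is in the spirit of the affine sieve \cite{BGS10}. Recovering a small part of an operator from one spectrum and a large known part goes back to Hochstadt and Lieberman \cite{HL78}. Step 3 in Section~\ref{S:value} is a version of the halving algorithm of learning theory \cite{Lit88}. Forced factors of determinants and divisor counting are used for a different enumeration problem in \cite{Jai26}.

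\section{The uniform random tree and its fringe}
\label{S:tree}

Throughout, $c$ and $C$ are positive absolute constants that may change from line to line, and logarithms are natural. Rooted trees are ordered, so there are at most $4^k$ of them with at most $k$ vertices. Write $|t|$ for the number of vertices of $t$. The {\em limb} $t_v$ is the subtree formed by $v$ and its descendants.

Let $\tau,\tau_0,\tau_1,\ldots$ be independent Galton--Watson trees with mean $1$ Poisson offspring distribution, and let $T_n$ be $\tau$ conditioned on $|\tau|=n$. This is the uniform labeled tree on $n$ vertices, given a uniform root and ordering, and we use the same symbol for both. Put $\sigma_j:=|\tau_0|+\cdots+|\tau_j|$. If $S_k$ is Poisson with mean $k$, the Otter--Dwass formula gives
\begin{equation}\label{dwass}
\prob\{\sigma_j=k\}=\frac{j+1}{k}\,\prob\{S_k=k-j-1\}\le C(j+1)k^{-3/2}.
\end{equation}
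In particular, $\prob\{|\tau|=k\}$ is decreasing in $k$ and of order $k^{-3/2}$.

Let $v=v_0,v_1,v_2,\ldots$ be the path from a vertex $v$ towards the root of $t$. As in \cite{BES12}, the {\em decomposition at $v$} is given by $t^0:=t_v$ and $t^i:=t_{v_i}\setminus t_{v_{i-1}}$. Conversely, $[t^0,\ldots,t^j]$ denotes the tree obtained by making the root of each $t^{i-1}$ a child of the root of $t^i$, in a uniformly chosen position.

\begin{Lemma}\label{L:fringe}
Put $w_n(k):=\prob\{S_{n-k}=n-k\}/\prob\{S_n=n-1\}$ for $k\le n$, and $w_n(k):=0$ for $k>n$. For any $F\ge0$,
\[
\E\sum_v F(t^0,\ldots,t^j)=n\,\E\big[F(\tau_0,\ldots,\tau_j)\,w_n(\sigma_j)\big],
\]
where the sum is over the vertices of $T_n$ of depth at least $j$.
\end{Lemma}

\begin{proof}
The case $j=0$ is the standard consequence of the cycle lemma in \cite[Section 5]{Jan16}. For general $j$, apply that case at $v_j$. A vertex has $d$ children with probability $e^{-1}/d!$, and summing over the $d$ positions of a marked child gives the probability $e^{-1}/(d-1)!$ of having $d-1$ children.
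\end{proof}

By Stirling's formula, $w_n(k)\to1$ when $k=o(n)$, and
$w_n(k)\le C\sqrt{n/(n-k+1)}\le C\sqrt k$ for $k\le n$. Hence, for $b\ge0$ and $m\ge\max(b,1)$,
\begin{equation}\label{sums}
\sum_{k\ge m}k^{-3/2}w_n(b+k)\le Cm^{-1/2},\qquad
\sum_{k\ge1}k^{-1/2}w_n(b+k)\le C\sqrt n.
\end{equation}

\begin{definition}
Let $K<|t|$. The {\em $K$-core} of $t$ consists of the vertices with $|t_v|>K$. The {\em $K$-pieces} are the maximal limbs with at most $K$ vertices. The {\em $K$-skeleton} is the core together with the positions and sizes of the pieces.
\end{definition}

Given the $K$-skeleton of $T_n$, the pieces are independent, and a piece of size $k$ is distributed as $T_k$. By Lemma~\ref{L:fringe}, the expected numbers of core vertices and of pieces are at most $CnK^{-1/2}$, and
\begin{equation}\label{smallmass}
\E[\text{total size of the $K$-pieces of size at most }b]\le Cn\sqrt{b/K}.
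\end{equation}
For fixed $k\le K$, probability fringe convergence \cite{Ald91,BES12} shows that the number of pieces of size $k$, divided by $n$, converges in probability to
$a_{K,k}:=\prob\{|\tau_0|=k,\ \sigma_1>K\}$.

\begin{Lemma}\label{L:top}
Suppose $2u^4<n$, and put $\sigma:=|\tau_1|+\cdots+|\tau_u|$. Let $\tilde T_k$, $k\ge1$, be copies of the $T_k$ that are independent of the $\tau_i$. There is a coupling in which, with probability at least $1-C/u$, we have $\sigma\le u^4$ and $T_n=[\tilde T_{n-\sigma},\tau_1,\ldots,\tau_u]$.
\end{Lemma}

\begin{proof}
A tree of size $n$ has at most one vertex of depth $u$ whose limb is larger than $n/2$. Since $\prob\{|\tau|=k\}$ is decreasing, the law of $T_n$ dominates the law of $[\tilde T_{n-\sigma},\tau_1,\ldots,\tau_u]$ restricted to $\{\sigma\le u^4\}$. Finally, $\prob\{\sigma>u^4\}\le u\,\E\min(|\tau|/u^4,1)\le C/u$.
\end{proof}

The only fact we need about the scaling limit is the following. It holds because the rescaled contour function of $T_n$ converges in distribution, in the uniform norm, to a continuous process \cite{Ald93}.

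\begin{Lemma}\label{L:balls}
Given $\delta,\eps>0$, there is $\kappa\in(0,1)$ such that for large $n$, with probability at least $1-\eps$, every ball of radius $\delta\sqrt n$ in $T_n$ has at least $\kappa n$ vertices.
\end{Lemma}

\section{Green functions and entropy}

\subsection{Green functions at rational points}

For a rooted tree $t$, let $\phi_t(z)$ be the characteristic polynomial of its adjacency matrix, and let $\psi_t(z)$ be that of $t$ with the root deleted. Put
\[
\Phi_t:=(\phi_t,\psi_t),\qquad g_t:=\psi_t/\phi_t=\sum_{k\ge0}m_kz^{-k-1},
\]
where $m_k$ counts closed walks of length $k$ from the root. The {\em Green function} $g_t$ has simple real poles with positive residues. With $y$ running over the children of the root, the Schur complement formula gives
\begin{equation}\label{recursion}
g_t=\frac{1}{z-\sum_y g_{t_y}},\qquad \psi_t=\prod_y\phi_{t_y}.
\end{equation}
So $\Phi_t$ depends on a limb $t_v$ only through $\Phi_{t_v}$. If $t$ is formed by joining the roots of $s$ and $s'$ by an edge, then
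\begin{equation}\label{edge}
\phi_t=\phi_s\phi_{s'}(1-g_sg_{s'}).
\end{equation}

Let $M$ be larger than a suitable absolute constant, and let $x\in\frac12\Z\cap[M,2M]$. We regard $g_t(x)$ as a point of $\Pone(\Q)=\Q\cup\{\infty\}$. Write $\den$ for the denominator in lowest terms, with $\den\infty=0$. Call $t$ {\em resonant} if $g_t(x)=\infty$, and {\em null} if $g_t(x)=0$. By \eqref{recursion} and the positivity of residues, $t$ is null exactly when the limb at some child of the root is resonant. Put
\[
\rho(x):=\prob\{\tau\text{ is resonant}\},\qquad K_M:=\lfloor\tfrac12\log M\rfloor .
\]
Thus $\tau$ is null with probability $1-e^{-\rho(x)}$.

The coefficients of $\phi_t$ count matchings, so their absolute values sum to at most $2^{|t|-1}$. Hence the numerator and denominator of $g_t(x)$ are at most $M^{2|t|}$ in absolute value. In particular, a non-zero denominator has at most $3|t|\log M$ prime factors.

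\begin{Lemma}\label{L:basic}
(a) If $x\notin\Z$, then no tree is resonant. If $x\in\Z$, then the star with $x^2$ leaves, rooted at its center, is resonant, and $\tau$ equals this star with probability at least $e^{-x^3}$.

\noindent
(b) The tree $[\tau_0,\ldots,\tau_j]$ is resonant with probability at most $(j+1)e^{-x^2}$. In particular, $\rho(x)\le e^{-x^2}$.

\noindent
(c) If $|s|,|t|\le K_M$ and $g_s(x)=g_t(x)$, then $g_s=g_t$.
\end{Lemma}

\begin{proof}
(a) Eigenvalues are algebraic integers. The star has Green function $z/(z^2-x^2)$ and probability $e^{-1-x^2}/(x^2)!$.

(b) A tree with maximal out-degree $D$ has spectral radius at most $2\sqrt D$. So some $\tau_i$ must have an out-degree of at least $x^2/4-1$. The probability that $\tau$ has an out-degree of at least $D$ is at most $\min_k(\prob\{|\tau|>k\}+k/D!)\le C(D!)^{-1/3}$.

(c) The polynomial $\phi_s\psi_t-\psi_s\phi_t$ has integer coefficients bounded by $4^{K_M}$ and vanishes at $x>1+4^{K_M}$. It is therefore zero.
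\end{proof}

For an integer $x$, let $Z_x(t)$ be the first non-zero Taylor coefficient of $\phi_t$ at $x$. It is an integer determined by the spectrum, and $0<|Z_x(t)|\le M^{2|t|}$.

\begin{Lemma}\label{L:divide}
Let $t$ be formed from $s$ and $s'$ as in \eqref{edge}. Suppose that $g_s(x)=a/q$ and $g_{s'}(x)=a'/q'$ in lowest terms, with $q,q'>0$, and that $N:=qq'-aa'\ne0$. Then $q$ divides $Z_x(s)$ and $N$ divides $Z_x(t)$. If $s'$ is null, then $Z_x(t)=Z_x(s)Z_x(s')$.
\end{Lemma}

\begin{proof}
Since $g_s(x)$ is finite, it equals a Taylor coefficient of $\psi_s$ divided by $Z_x(s)$. So $q\mid Z_x(s)$, and likewise $q'\mid Z_x(s')$. By \eqref{edge}, $Z_x(t)=(Z_x(s)/q)(Z_x(s')/q')N$. If $s'$ is null, then $q'=1$ and $N=q$.
\end{proof}

\subsection{Entropy}

For discrete random variables $U$ and $V$, let $\iota(U)$ be $-\log\prob\{U=u\}$ evaluated at $u=U$, and define $\iota(U\mid V)$ similarly. Their means are the entropies $H(U)$ and $H(U\mid V)$. We use three standard facts.

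\begin{itemize}
\item[(E1)] If $V$ is a function of $U$, then $\iota(U)-\iota(V)$ is non-negative and has mean $H(U\mid V)$.
\item[(E2)] Up to an additive constant, $H(U\mid V)$ is the least expected length, or {\em cost}, of a prefix-free description of $U$ to a reader who knows $V$. Naming a member of a known set of size $N\ge 2$ costs $O(\log N)$, and writing out a tree $t$ costs $O(|t|)$.
\item[(E3)] There is a random variable $W$ with $H(W)\le2H(U\mid V)+1$ such that $U$ is a function of $(V,W)$.
\end{itemize}

For (E3), take the rank of $U$ when its possible values are sorted by decreasing conditional probability. Then $\log W\le\iota(U\mid V)$, and $H(W)\le 2\E\log W+1$.

\section{Statement of results}

\subsection{The spectrum determines the shape}

We equip trees with the graph distance and write $\dGH$ for the Gromov--Hausdorff distance. The spectrum is the multiset of eigenvalues of the adjacency matrix.

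\begin{Theorem}\label{T:shape}
(a) Let $T_n$ and $T_n'$ be uniform random labeled trees on $n$ vertices, coupled in any way such that they have the same spectrum almost surely. Then
\[
n^{-1/2}\,\dGH(T_n,T_n')\to0\quad\text{in probability.}
\]

\noindent
(b) There are deterministic maps $D_n$ from spectra to trees such that
\[
n^{-1/2}\,\dGH\big(T_n,D_n(\operatorname{spec}T_n)\big)\to0\quad\text{in probability.}
\]
\end{Theorem}

\begin{remark}
One admissible coupling chooses $T_n'$ uniformly among the labeled trees cospectral with $T_n$. So, for almost every tree, almost all of its cospectral mates lie within distance $o(\sqrt n)$ of it. By contrast, two independent uniform trees lie at distance of order $\sqrt n$. Part (b) shows that the spectrum determines every continuous functional of the limiting continuum random tree. For example, it determines the diameter of $T_n$ up to a factor $1+o(1)$.
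\end{remark}

\subsection{The number of cospectral trees}

In an unrooted tree, a limb is a component left by deleting an edge, rooted at the end of that edge. An {\em exchange} replaces a limb $s$ by a rooted tree $s'$ with $\Phi_{s'}=\Phi_s$. By \eqref{edge} it preserves the spectrum; this is Schwenk's construction.

For a tree $t$ on $n$ vertices, let $\NN(t)$ be the number of labeled trees on $\{1,\ldots,n\}$ with the spectrum of $t$. Let $\NN_K(t)$ count those that are isomorphic to a tree obtained from $t$ by exchanging disjoint limbs with at most $K$ vertices each. Thus $\NN_K(t)\le\NN(t)\le n^{n-2}$.

\begin{Theorem}\label{T:count}
(a) There is a constant $h>0$ such that
\[
\frac1n\log\frac{\NN(T_n)}{n^{n-2}}\to-h\quad\text{in }L^1.
\]

\noindent
(b) For all sufficiently large $K$,
\[
\limsup_{n\to\infty}\frac1n\,\E\log\frac{\NN(T_n)}{\NN_K(T_n)}\le CK^{-c}.
\]
\end{Theorem}

\begin{remark}
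Theorem~\ref{T:shape} concerns almost all cospectral mates, and we do not exclude rare mates of a different shape. Theorem~\ref{T:count} compares cardinalities, and we do not prove that a typical mate is itself obtained by exchanges. We make no claim that $D_n$ can be computed efficiently.
\end{remark}

\section{Prime factors of Green functions}

\subsection{A random walk on the projective line}

We use Helfgott's theorem \cite{Hel08} in the form given in \cite[Theorem 1.2]{Kow13}: if $p$ is prime and $S$ is a symmetric generating subset of $\SL_2(\F_p)$ containing the identity, then either $S^3=\SL_2(\F_p)$ or $|S^3|\ge|S|^{1+1/3024}$. By iteration, for every $r\ge1$,
\begin{equation}\label{growth}
S^r=\SL_2(\F_p)\quad\text{or}\quad|S^r|\ge\exp(cr^c).
\end{equation}

\begin{Lemma}\label{L:walk}
There is an absolute constant $\alpha\in(0,1)$ with the following property. Let $\theta\ne0$ and $a_1,\ldots,a_u$ lie in $\F_p$. Let $\ell_1,\ldots,\ell_u$ be independent Poisson variables with mean $1/e$, and put $A_i(\zeta):=1/(a_i-\theta\ell_i-\zeta)$. Then, for all $\zeta,\xi\in\Pone(\F_p)$,
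\[
\prob\{A_u\cdots A_1\zeta=\xi\}\le C\big(p^{-1}+e^{-2u^\alpha}\big).
\]
The same holds over $\Q$ without the term $p^{-1}$.
\end{Lemma}

\begin{proof}
Write $A_i=J_iU^{\ell_i}$, where $U\zeta=\zeta+\theta$ and $J_i\zeta=1/(a_i-\zeta)$. These maps act unitarily on $\ell^2(\Pone(\F_p))$. Two steps of the walk turn a probability vector $f$ into one of norm $\|P'Pf\|$, where $P=\E U^{\ell_1}$, $P'=\E V^{\ell_1}$ and $V=J_i^{-1}UJ_i$. The unipotent elements $U$ and $V$ have different fixed points, so $S:=\{1,U^{\pm1},V^{\pm1}\}$ generates $\SL_2(\F_p)$.

Suppose that $k\ge2$, that $\lambda:=\|f\|^2\ge\max(12/p,e^{-k})$, and that $\|P'Pf\|^2\ge(1-\eps^2)\lambda$ with $\eps>0$. We claim that $\eps\ge k^{-C}$. The identity
\[
\|f\|^2-\|Pf\|^2=\tfrac12\E\|U^{\ell_1}f-U^{\ell_2}f\|^2
\]
gives $\|Uf-f\|\le C\eps\|f\|$, and hence $\|Pf-f\|\le C\eps\|f\|$. The same identity for $P'$, applied to $Pf$, then gives $\|Vf-f\|\le C\eps\|f\|$. So, with $r:=\lfloor c/\eps\rfloor$,
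\begin{equation}\label{invariant}
\|\gamma f-f\|\le\|f\|/10\quad\text{for all }\gamma\in S^r.
\end{equation}
We may assume that $r\ge10$. If $S^r$ were the whole group, averaging \eqref{invariant} would give $\lambda\le2/p$. So $|S^r|\ge\exp(cr^c)$ by \eqref{growth}.

Every point is moved along a cycle of length $p>10$ by $U$ or by $V$. If $f$ exceeded $\|f\|/2$ somewhere, then by \eqref{invariant} it would exceed $0.4\|f\|$ at ten points, which is impossible. Thus $f^2\le\lambda/4$ everywhere.

Let $B:=\{f\ge\lambda/100\}$, so that $|B|\le100e^k$ and $\|f-f1_B\|\le\|f\|/10$. By \eqref{invariant}, $\langle f1_B,\gamma(f1_B)\rangle>\lambda/2$ for $\gamma\in S^r$. So each such $\gamma$ maps three distinct points of $B$ into $B$. A M\"obius map is determined by the images of three points, whence $|S^r|\le2|B|^6$. Comparing the two bounds on $|S^r|$ proves the claim.

The claim shows that after $k^C$ steps the squared norm is at most $\max(12/p,e^{-k})$. The same argument applies to the inverse maps. The probability in the lemma is the inner product of the law of the image of $\zeta$ under the first half of the maps with the law of the preimage of $\xi$ under the second half. The Cauchy--Schwarz inequality gives the bound. For the statement over $\Q$, reduce modulo $p$ and let $p\to\infty$.
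\end{proof}

\subsection{Admissible points}

Write $\omega(q)$ for the number of distinct prime factors of $q$, with $\omega(0):=0$.

\begin{Lemma}
There is an absolute constant $C_0$ such that $[M,2M]$ contains both an integer $x$ and an element $x$ of $\Z+\frac12$ for which
\begin{equation}\label{admissible}
\E\,\omega(\den g_{T_k}(x))\le C_0k^3\log\log M\quad\text{for all }k\ge1.
\end{equation}
\end{Lemma}

\begin{proof}
Let $|t|=k$, and let $Q\in\Z[z]$ be the reduced monic denominator of $g_t$. Unless $t$ is resonant, $\den g_t(x)$ divides the non-zero integer $2^kQ(x)$. Choose $x$ uniformly from either class. An odd prime $p\le M$ divides $2^kQ(x)$ with probability at most $Ck/p$. At most $2k$ primes larger than $M$ divide a non-zero $\den g_t(x)$. So the average of $\omega(\den g_t(x))$ is at most $Ck\log\log M$. Hence the average of $\sum_kk^{-3}\E\,\omega(\den g_{T_k}(x))$ is at most $C\log\log M$.
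\end{proof}

We call $x\in\frac12\Z\cap[M,2M]$ {\em $M$-admissible} if it satisfies \eqref{admissible}. For $G=a/q$ and $\xi=a'/q'$ in $\Pone(\Q)$, both in lowest terms, put $\Delta(G,\xi):=|aq'-qa'|$. A prime divides $\Delta(G,\xi)$ exactly when $G$ and $\xi$ have the same reduction modulo that prime. Note that $\Delta(G,\infty)=\den G$. For a set $\LL$ of primes, the {\em $\LL$-part} of a positive integer is its largest divisor composed of primes in $\LL$.

\begin{Proposition}\label{P:primes}
Let $x$ be $M$-admissible. Suppose that $u\ge\log\log M$, $2u^4<n$ and $u^2\rho(x)\le1$. Fix $\xi\in\Pone(\Q)$, a set $\mathcal B\subset\Pone(\Q)$ and a set $\LL$ of primes, with $|\mathcal B|,|\LL|\le e^{u^\alpha}$. With probability at least $1-C/u$, the value $G:=g_{T_n}(x)$ has the following properties.
\begin{itemize}
\item[(a)] $G\notin\mathcal B\cup\{\xi,\infty\}$.
\item[(b)] At most $u^{15}$ primes in $\LL$ divide $\Delta(G,\xi)$.
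\item[(c)] Both $|G|$ and the $\LL$-part of $\den G$ are at most $M^{u^{20}}$.
\end{itemize}
\end{Proposition}

\begin{proof}
We may assume that $u$ is large. Use Lemma~\ref{L:top}, and call $(\tau_1,\ldots,\tau_u)$ {\em good} if $\sigma\le u^4$ and no $\tau_i$ is null. Outside an event of probability $C/u$, the sequence is good and $G=A\zeta$, where
\[
A=A_u\cdots A_1,\qquad A_i(\zeta)=\frac1{g_{\tau_i}(x)^{-1}-\zeta},
\]
and $\zeta$ is one of the $u^4$ values $g_{\tilde T_k}(x)$, $n-u^4\le k<n$. These values are independent of the $\tau_i$. We condition on them and take union bounds over them.

The number $\ell_i$ of leaves attached to the root of $\tau_i$ is Poisson with mean $1/e$, and it is independent of the other limbs attached to that root. A leaf has Green function $1/x$. So, given the other limbs, and provided none of them is resonant, the maps $A_i$ are as in Lemma~\ref{L:walk} with $\theta=1/x$. The statement of that lemma over $\Q$ gives (a).

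For (b), call a prime {\em exceptional} if it is $2$, or divides the numerator of $x$, or divides $\den g_s(x)$ for one of those other limbs $s$. The numerator of $x$ is $\den g_{T_1}(x)$. By \eqref{admissible}, the expected number of exceptional primes on the good event is at most $Cu\cdot u^{12}\log\log M\le Cu^{14}$. Modulo any other prime the maps $A_i$ reduce to maps as in Lemma~\ref{L:walk}. So the expected number of other primes in $\LL$ that divide some $\Delta(A\zeta,\xi)$ is at most
\[
Cu^4\sum_{p\in\LL}\big(p^{-1}+e^{-2u^\alpha}\big)\le Cu^5.
\]
Markov's inequality gives (b).

For (c), note that for a good sequence $A$ is given by a non-singular integer matrix with entries at most $R:=M^{3u^4}$ in absolute value. Fix $\zeta=\zeta_1/\zeta_2$ in lowest terms and an integer $Q>2R^2$. Suppose that two good sequences, whose matrices have bottom rows $(a,b)$ and $(\tilde a,\tilde b)$, both satisfy $Q\mid\den A\zeta$. Then $Q$ divides $a\zeta_1+b\zeta_2$ and $\tilde a\zeta_1+\tilde b\zeta_2$. So it divides $a\tilde b-\tilde ab$, which must therefore vanish. All such sequences thus have the same value of $A^{-1}\infty$. By Lemma~\ref{L:walk}, their total probability is at most $Ce^{-2u^\alpha}$.

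The same bound holds for the good sequences with $|A\zeta|>8R^2$. Indeed, they satisfy $|a\zeta_1+b\zeta_2|<\max(|\zeta_1|,|\zeta_2|)/(4R)$, so any two of them have $|a\tilde b-\tilde ab|<1$.

For each $p\in\LL$, take $Q$ to be the least power of $p$ exceeding $2R^2$. Outside an event of probability $Cu^4e^{-u^\alpha}$, we get that $|G|\le8R^2$ and that each $p\in\LL$ contributes a factor of at most $2R^2$ to $\den G$. Now apply (b) with $\xi=\infty$, and note that $(2R^2)^{u^{15}}\le M^{u^{20}}$.
\end{proof}

\section{Recovering a Green function from one value}
\label{S:value}

\subsection{The decoding procedure}

Let $R_K(t)$ consist of the $K$-skeleton of $t$ and the Green functions of its $K$-pieces. By \eqref{recursion}, it determines $g_t$. The next result says that the single number $g_t(x)$ nearly determines it.

\begin{Proposition}\label{P:value}
Let $x$ be $M$-admissible, and suppose that $K:=K_M<n$ and $\rho(x)\sqrt n\le1$. Then
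\begin{align}
H\big(R_K(T_n)\mid g_{T_n}(x)\big)&\le Cn\big(K^{-c}+\rho(x)\sqrt n\big),\label{value1}\\
H\big(\Phi_{T_n}\mid R_K(T_n)\big)&\le CK^3\sqrt n\log n.\label{value2}
\end{align}
\end{Proposition}

\begin{proof}
Write $t=T_n$ and $G_v:=g_{t_v}(x)$. We first describe the skeleton, at expected cost $CnK^{-1/2}\log K$. We then work down from the root.

Suppose that the reader knows $G_v$ for a core vertex $v$. If $G_v=0$, we write out $t_v$. Otherwise, all the values $G_y$ at the children $y$ of $v$ are finite, and the reader knows their sum $\Gamma=x-1/G_v$. Call a child {\em minor} if it is not the first child of largest size. We describe $G_y$ for each minor child, and the reader finds the remaining value by subtraction. We do not descend into limbs that have been written out. On reaching a piece, the reader obtains its Green function from Lemma~\ref{L:basic}(c). Flags indicating which case occurs cost $CnK^{-1/2}$ in expectation.

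\medskip\noindent
{\bf Step 1: null limbs.}
A vertex that lies in a null limb is of one of two kinds. The first kind belongs to $t_v\setminus t_y$ for some $v$ and some child $y$ of $v$ with $t_y$ resonant. By Lemma~\ref{L:fringe} and \eqref{sums}, the expected number of these is at most $Cn\rho(x)\sqrt n$.

At any other vertex of a null limb, there is a $j$ such that $[t^0,\ldots,t^j]$ is resonant and none of $t^1,\ldots,t^j$ is null. Let $E_j$ be the corresponding event for $\tau_0,\ldots,\tau_j$. Lemmas~\ref{L:basic}(b) and~\ref{L:walk} give
\[
\prob(E_j)\le\min\big((j+1)e^{-x^2},\,Ce^{-2j^\alpha}\big),
\]
and \eqref{dwass} gives $\E\,w_n(\sigma_j)^{3/2}\le C(j+1)$. By Lemma~\ref{L:fringe} and H\"older's inequality, the expected number of vertices of the second kind is at most $Cn\sum_j(j+1)^{2/3}\prob(E_j)^{1/3}\le Cn/M$.

\medskip\noindent
{\bf Step 2: small minor children.}
Let $y$ be a minor child of $v$ and put $b:=|t_y|$, so that $|t_v\setminus t_y|\ge b$. If $|t_v|>b^2$, we write out $t_y$. By Lemma~\ref{L:fringe} and \eqref{sums}, the total expected cost is at most
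\[
Cn\sum_{b\ge1}b\cdot b^{-3/2}\max(b^2,K)^{-1/2}\le CnK^{-1/4}.
\]

\medskip\noindent
{\bf Step 3: the other minor children.}
Now $K<|t_v|\le b^2$. So $b$ is large and $\log M\le2b^2$. Put
\[
u:=\lfloor b^{1/100}\rfloor,\qquad L:=u^\alpha/3,\qquad D:=M^{b^{1/5}}.
\]
Call a prime $p$ {\em frequent} if
\[
\prob\{|\tau|\le b^2,\ \tau\text{ is not resonant},\ p\mid\den g_\tau(x)\}\ge e^{-2L},
\]
and {\em rare} otherwise. There are at most $6b^4e^{2L}\le e^{u^\alpha}$ frequent primes.

Start with all non-resonant trees of size $b$ as candidates for $t_y$. Call a rare prime {\em popular} if it divides $\den g_s(x)$ for at least a fraction $e^{-L}$ of the current candidates $s$. If $\den G_y$ has a rare prime factor that is not popular, select the least one and keep only the candidates whose denominators it divides. Repeat for as long as possible. The tree $t_y$ always remains a candidate, so at most $2b/L$ primes are selected.

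Let $\PP$ be the final set of popular primes. It depends only on $t_y$, and it can be computed from the list of selected primes. It contains every rare prime factor of $\den G_y$, and $|\PP|\le6b^3e^L$.

We declare a failure, and write out $t_y$, in two cases. The first is that $|G_y|$ or the frequent part of $\den G_y$ exceeds $D$. By Proposition~\ref{P:primes}(c), this has probability at most $C/u$ for $T_b$. The second is that a prime in $\PP$ divides $\den G_{y'}$ for a sibling $y'$ of $y$. Under the product law in Lemma~\ref{L:fringe}, the siblings are independent of $t_y$, so this has probability at most $|\PP|e^{-2L}\le6b^3e^{-L}$.

Suppose there is no failure. Then each selected prime divides $\den\Gamma$, which has at most $6b^4$ prime factors. We name the selected primes at cost $C(b/L)\log b$, and the reader computes $\PP$. By partial fractions, there is a unique $\beta\in[0,1)$ whose denominator is composed of primes in $\PP$ and such that $\den(\Gamma-\beta)$ has no prime factor in $\PP$. The reader computes $\beta$. Since the siblings contribute no primes from $\PP$, the denominator of $G_y-\beta$ is the frequent part of $\den G_y$, which is at most $D$.

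Distinct rationals with denominators at most $D$ differ by at least $D^{-2}$. So it remains to specify the real number $G_y$ with error less than $D^{-2}/2$. If $b\ge(\log M)^2$, we do this directly, at cost $C\log D\le Cb^{7/10}$. Otherwise, the walk counts of $t_y$ satisfy $m_k\le b^k\le M^{k/2}$. It then suffices to give $m_k$ for $k\le\lceil5b^{1/5}\rceil$, at cost $Cb^{2/5}\log b$.

Thus a success costs at most $Cb^{1-c}$. We sum using Lemma~\ref{L:fringe} and \eqref{sums}, with the bound $w_n\le Cb$ for failures of the second kind. The expected cost of this step is at most
\[
Cn\sum_{b>\sqrt K}b^{-3/2}\Big(b^{-1/2}\big(b^{1-c}+b/u\big)+b^5e^{-L}\Big)\le CnK^{-c}.
\]
This proves \eqref{value1}.

\medskip\noindent
{\bf Step 4: common factors.}
By \eqref{recursion}, $\phi_t$ is the product of $1/g_{t_v}$ over the core and $\phi_s$ over the pieces $s$. Given $R_K(t)$, it therefore suffices to describe $\prod_s\gcd(\phi_s,\psi_s)$.

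Let $f$ be a monic irreducible factor of $\gcd(\phi_s,\psi_s)$. We claim that $f$ divides the characteristic polynomials of two sibling limbs in $s$. Indeed, $f$ divides $\phi_{s_y}$ for some child $y$ of the root. If there is only one such child, then \eqref{recursion} shows that $f$ also divides $\psi_{s_y}$, and we repeat the argument in $s_y$.

Put $\pi_f:=\prob\{|\tau|\le K,\ f\mid\phi_\tau\}$, so that $\sum_f\pi_f\le K$. By Lemma~\ref{L:fringe}, the expected number of distinct factors $f$ that occur is at most
\[
\sum_f\min\big(1,Cn\sqrt K\pi_f^2\big)\le CK^{5/4}\sqrt n.
\]
Each of them, with its multiplicity, costs $C(K+\log n)$ to describe. This proves \eqref{value2}.
\end{proof}

\begin{Corollary}\label{C:green}
For large $K$ and $n>K$, we have $H(R_K(T_n)\mid g_{T_n})\le CnK^{-c}$. For all $n$, we have $H(\Phi_{T_n}\mid g_{T_n})\le Cn^{1-c}$.
\end{Corollary}

\begin{proof}
Take $M=e^{2K}$ and an admissible $x\notin\Z$, so that $\rho(x)=0$. For the second claim take $K=\lfloor n^{1/10}\rfloor$.
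\end{proof}

\subsection{The entropy of the Green function}

\begin{Lemma}\label{L:crude}
$H(g_{T_n})\ge n^{1-o(1)}$.
\end{Lemma}

\begin{proof}
By Corollary~\ref{C:green}, it suffices to prove this bound for $H(\phi_{T_n})$. Let $M=(\log n)^{1/4}$ and let $x$ be an admissible integer. Put
\[
u:=\lceil(2\log n)^{1/\alpha}\rceil,\qquad u':=\lceil u^{21/\alpha}\rceil,\qquad k:=3(u')^4.
\]
Consider the vertices of $T_n$ that have exactly two children, the first carrying the star with $x^2$ leaves and the second a limb of size $k$. Their number $V$ has mean $n^{1-o(1)}$, by Lemmas~\ref{L:fringe} and~\ref{L:basic}(a). Condition on the tree outside these $V$ limbs of size $k$. The limbs are then independent copies of $T_k$.

Fix a possible value $\phi$ of $\phi_{T_n}$. Let $\LL$ be the set of prime factors of the corresponding integer $Z_x$, so that $|\LL|\le n^2\le e^{u^\alpha}$. If $\phi_{T_n}=\phi$, then by Lemma~\ref{L:divide} each of the $V$ limbs $s$ is either resonant or has all the prime factors of $\den g_s(x)$ in $\LL$.

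This event has probability at most $1/2$ for $T_k$. Indeed, by Proposition~\ref{P:primes}(c), up to probability $C/u$ it confines $g_{T_k}(x)$ to a fixed set of at most $3M^{3u^{20}}$ rationals. By Proposition~\ref{P:primes}(a) with $u'$ in place of $u$, that set has probability at most $C/u'$. So the conditional probability of $\{\phi_{T_n}=\phi\}$ is at most $2^{-V}$, and $H(\phi_{T_n})\ge\E V\cdot\log2$.
\end{proof}

\begin{Proposition}\label{P:rate}
There is a constant $h\in(0,\log 4]$ such that $\iota(g_{T_n})/n\to h$ in $L^1$.
\end{Proposition}

\begin{proof}
Fix a large $K$ and put $h_K:=\sum_{k\le K}a_{K,k}H(g_{T_k})$. The information $\iota(R_K(T_n))$ is the information of the skeleton, which has mean at most $CnK^{-1/2}\log K$, plus a sum of conditionally independent terms, one for each piece. By the law of large numbers, this sum divided by $n$ converges to $h_K$ in $L^1$. By (E1) and Corollary~\ref{C:green},
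\[
\limsup_{n\to\infty}\E\,|\iota(g_{T_n})/n-h_K|\le CK^{-c}.
\]
Hence $h_K$ converges to a limit $h$, we have $\iota(g_{T_n})/n\to h$ in $L^1$, and $h\ge h_K-CK^{-c}$. For $K/2\le k\le K$ we have $a_{K,k}\ge cK^{-2}$. So Lemma~\ref{L:crude} gives $h_K\ge K^{-o(1)}$, and therefore $h>0$. The upper bound holds because there are at most $4^n$ trees.
\end{proof}

\section{Counting cospectral trees: Proof of Theorem~\ref{T:count}}

\subsection{A short list of primes}

For a finite set $\XX$ of integers, put $Z_\XX(t):=\prod_{x\in\XX}Z_x(t)$. The following result passes from rooted data to the spectrum.

\begin{Proposition}\label{P:list}
Fix $\eps>0$. For large $n$ there is a set $\XX$ of integers in $[1,\log n]$, whose cardinality depends only on $\eps$, with the following property. For each $m\in[n^{9/10},n]$ there is a set $\Pi(T_m)$ of at most $m/(\log n)^2$ primes, determined by $T_m$, such that:
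\begin{itemize}
\item[(a)] each prime in $\Pi(T_m)$ divides $Z_\XX(t)$ whenever $t$ equals $T_m$ or has $T_m$ as a limb;
\item[(b)] $H(\Phi_{T_m}\mid\Pi(T_m))\le\eps m$.
\end{itemize}
\end{Proposition}

\begin{proof}
Put $B:=\lceil6/h\rceil+2$, which is an absolute constant. Let $\delta>0$ be small, and put $\Lambda:=\lceil\delta^{-1}\log^2(1/\delta)\rceil$. For $1\le i\le\Lambda$, define
\[
M_i:=(\log n)^{4^{i-\Lambda-1}},\qquad \rho_i:=\rho(x_i),\qquad s_i:=\delta^2\rho_i^{-2},
\]
where $x_i$ is an $M_i$-admissible integer. Let $\XX:=\{x_1,\ldots,x_\Lambda\}$. By Lemma~\ref{L:basic}, $s_1$ exceeds every fixed power of $\log n$, each $s_{i+1}$ exceeds every fixed power of $s_i$, and $s_\Lambda=n^{o(1)}$. We drop the index $i$ when the level is understood.

Call a vertex $v$ {\em exposed} at level $i$ if, for some integer $r\in[\sqrt s/2,\sqrt s]$, the decomposition at $v$ has the following properties at the point $x=x_i$.
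\begin{itemize}
\item[(i)] $s/2\le|t^0|\le s$.
\item[(ii)] The root of $t^1$ has a single child, whose limb $t^*$ has $Bs\le|t^*|\le2Bs$.
\item[(iii)] $|t^2|+\cdots+|t^{r+1}|<s/2$, and none of these $r$ trees is null.
\item[(iv)] $t^{r+2}$ is null and $|t^{r+2}|\le\rho^{-3}$.
\end{itemize}
Thus $v$ has one sibling, which is much larger, and a thin neck leads from their parent to a vertex at which the tree is cut. The level and $r$ are unique. The {\em chamber} of $v$ is the limb at $v_{r+1}$. It has at most $(2B+2)s$ vertices.

\medskip\noindent
{\bf Step 1: most vertices lie in an exposed limb.}
Let $E_i$ be the event that, for some $j$, the sequence $([\tau_0,\ldots,\tau_j],\tau_{j+1},\tau_{j+2},\ldots)$ satisfies (i)--(iv) at level $i$. This event is decided by the first time $j_i$ at which $\sigma_j>2\rho_i^{-3}$. Since $j_i\le2\rho_i^{-3}$, we have $\sigma_{j_i}\le s_{i+1}/4$ with probability $1-o(1)$.

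Condition on the trees up to time $j_{i-1}$, and suppose that $\sigma_{j_{i-1}}\le s_i/4$. (For $i=1$ there is no conditioning.) By \eqref{dwass}, $\sum_j\prob\{\sigma_j=k\}\ge ck^{-1/2}$. So the expected number of later times $j$ with $\sigma_j\in[s/2,s]$ is at least $c\sqrt s$. The next tree satisfies (ii) with probability at least $c/\sqrt s$, and this can happen for only one such $j$.

For each $r$, the size condition in (iii) has probability at least $c$, by the stable limit theorem. One of the $r$ trees is null with probability at most $r\rho\le\delta$. So (iii) has probability at least $c$ when $\delta$ is small. Property (iv) has probability at least $1-e^{-\rho}-C\rho^{3/2}\ge\rho/2$. Summing over $r$, the conditional probability of $E_i$ is at least $c\rho\sqrt s=c\delta$.

Hence some $E_i$ occurs with probability at least $1-(1-c\delta)^\Lambda-o(1)\ge1-\delta$. Apply Lemma~\ref{L:fringe} to the disjoint events that this is first witnessed at index $j$. On these events $\sigma_j=n^{o(1)}$, so $w_m(\sigma_j)\to1$. It follows that the expected number of vertices of $T_m$ lying in no exposed limb is at most $2\delta m$.

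\medskip\noindent
{\bf Step 2: the integer attached to an exposed vertex.}
Let $v$ be exposed. Remove $t_v$ from its chamber, root the remainder at $v_1$, and let $\gamma$ be the value at $x$ of the resulting Green function. Then
\[
\gamma=\frac1{x-g_{t^*}(x)-\gamma'}
\]
provided $\gamma'$ is finite, where $\gamma'$ is the corresponding value for the neck $t^2\cup\cdots\cup t^{r+1}$ rooted at $v_2$. Write $g_{t_v}(x)=a/q$ and $\gamma=a'/q'$ in lowest terms, and put
\[
N(v):=qq'-aa'.
\]

Let $\mathcal D$ consist of $\infty$ and all the ratios $(q-\tilde q)/(a-\tilde a)$, where $a/q\ne\tilde a/\tilde q$ now range over the finite values at $x$ of Green functions of trees with at most $s$ vertices. Then $|\mathcal D|\le16^s+1$. If $\gamma\notin\mathcal D$, two different finite values of $g_{t_v}(x)$ cannot give the same $N(v)$. So $\gamma$ and $N(v)$ determine $g_{t_v}(x)$.

Call $v$ {\em regular} if $\gamma\notin\mathcal D$, $g_{t_v}(x)$ is finite, $N(v)\ne0$, and $\omega(|N(v)|)\le s^{1-\alpha/200}$. Fix $r$, and condition the product law in Lemma~\ref{L:fringe} on (i)--(iv). Then $t_v$, $t^*$ and the neck are independent. We claim that $v$ is regular with probability at least $1-C\delta$ for large $n$.

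First, $\gamma'$ is finite with probability $1-o(1)$. This follows from Lemma~\ref{L:walk} over $\Q$, since (iii) has probability at least $c$. Given a finite $\gamma'$, the event $\gamma\in\mathcal D$ confines $g_{t^*}(x)$ to a set of at most $16^s+1$ points. Given $|t^*|=k$, Propositions~\ref{P:value} and~\ref{P:rate}, together with (E1) and Markov's inequality, show that $\iota(g_{T_k}(x))\ge hk/2\ge3s$ with probability at least $1-C\delta$. Since $16^se^{-3s}\to0$, we get $\prob\{\gamma\in\mathcal D\}\le C\delta$.

Next, given $\gamma$, apply Proposition~\ref{P:primes} to $t_v$. Take $\xi=1/\gamma$ and $u=\lfloor s^{1/100}\rfloor$, and let $\LL$ be the set of primes up to $e^{u^\alpha}$. Note that $|N(v)|=\Delta(g_{t_v}(x),\xi)\le M^{Cs}$. With probability $1-o(1)$, the value $g_{t_v}(x)$ is finite, $N(v)\ne0$, and
\[
\omega(|N(v)|)\le u^{15}+Cs(\log M)/u^\alpha\le s^{1-\alpha/200}.
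\]
This proves the claim.

\medskip\noindent
{\bf Step 3: the list.}
Let $\mathcal V$ be the set of exposed vertices that have no exposed proper ancestor. Let $\Pi(T_m)$ be the set of primes dividing $N(v)$ for some regular $v\in\mathcal V$. The limbs $t_v$, $v\in\mathcal V$, are disjoint. So $|\Pi(T_m)|\le2ms_1^{-\alpha/200}\le m/(\log n)^2$.

Let $t$ be as in (a), and root $t\setminus t_v$ at $v_1$. By (iv), the limb of this tree at $v_{r+2}$ is null, whatever lies beyond that vertex. So the Green function of $t\setminus t_v$ takes the value $\gamma$ at $x$. Lemma~\ref{L:divide} gives $N(v)\mid Z_x(t)$ for regular $v$, and (a) follows.

\medskip\noindent
{\bf Step 4: decoding.}
Write out $T_m$ with the limbs $t_v$, $v\in\mathcal V$, omitted, and give the position, size, level and value of $r$ for each of them. By Step 1, the expected cost is at most $C\delta m$. It remains to describe $\Phi_{t_v}$ for $v\in\mathcal V$. We do so in increasing order of chamber size.

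We check that any other $v'\in\mathcal V$ in the chamber of $v$ has a smaller chamber. Its level cannot be higher than that of $v$, because its limb would be too large. If its level is lower, the assertion is clear. If the levels agree, then (i)--(iii) force $v'$ to lie in $t^*$, strictly below its root. The neck of $v'$ cannot contain $t_v$, by (iii). So the chamber of $v'$ is contained in $t^*$.

On reaching $v$, the reader can therefore compute $\gamma$. If $v$ is not regular, we write out $t_v$. Otherwise we describe $N(v)$ by naming its prime factors in $\Pi(T_m)$, their exponents, and a sign. This costs $Cs^{1-\alpha/200}\log n=o(s)$, and the reader deduces $g_{t_v}(x)$. We then describe $\Phi_{t_v}$ by a code that is optimal given this value and $|t_v|$.

By Step 2 and Proposition~\ref{P:value}, the mean cost for one exposed vertex, under the conditioned product law, is at most $C\delta s$. The probabilities of (i)--(iv), summed over $r$, total at most $Cs^{-1/2}s^{-1/2}\sqrt s\,\rho=C\delta/s$. We bound the sum over $\mathcal V$ by the sum over all exposed vertices. By Lemma~\ref{L:fringe}, each level then costs at most $C\delta^2m$ in expectation. The total expected cost is at most $C(\delta+\Lambda\delta^2)m$, which is less than $\eps m$ for small $\delta$.
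\end{proof}

\subsection{Completion of the proof}

Take $m=n$ in Proposition~\ref{P:list}. The polynomial $\phi_{T_n}$ determines $Z_\XX(T_n)$, which has at most $n^2$ prime factors. Naming $\Pi(T_n)$ among them costs $Cn/\log n$. Since $\eps$ is arbitrary,
\begin{equation}\label{unroot}
H(\Phi_{T_n}\mid\phi_{T_n})=o(n).
\end{equation}
Both $\phi_{T_n}$ and $g_{T_n}$ are functions of $\Phi_{T_n}$. So (E1), \eqref{unroot}, Corollary~\ref{C:green} and Proposition~\ref{P:rate} give $\iota(\phi_{T_n})/n\to h$ in $L^1$. This is part (a), because $\iota(\phi_{T_n})=\log(n^{n-2}/\NN(T_n))$.

For part (b), let $R_K^+$ consist of the $K$-skeleton of $T_n$ and the pairs $\Phi_s$ of its pieces. Two trees with the same $R_K^+$ differ by exchanges of their pieces. So $\log(n^{n-2}/\NN_K(T_n))\le\iota(R_K^+)$, and
\[
\E\log\frac{\NN(T_n)}{\NN_K(T_n)}
\le H(R_K^+\mid\phi_{T_n})
\le H(R_K^+\mid R_K)+H(R_K\mid g_{T_n})+H(g_{T_n}\mid\phi_{T_n}).
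\]
By Corollary~\ref{C:green}, the first term is at most $C\,\E\sum_s|s|^{1-c}$, where the sum is over the pieces. There are at most $CnK^{-1/2}$ pieces on average, so H\"older's inequality bounds this by $CnK^{-c/2}$. The second term is at most $CnK^{-c}$, and the third is $o(n)$ by \eqref{unroot}. \qed

\section{Hearing the shape: Proof of Theorem~\ref{T:shape}}

Write $T=T_n$ and $T'=T_n'$, and give each of them a uniform root and ordering. Objects belonging to $T'$ carry a prime.

\subsection{Common coordinates for two cospectral trees}

Fix $0<\eta_0<\eta<1$. Let $\Sigma$ be the $\lfloor\eta n\rfloor$-skeleton of $T$, so that $H(\Sigma)=O(\sqrt n\log n)$. Call a piece {\em large} if it has at least $\eta_0n$ vertices. List the large pieces as $P_1,\ldots,P_J$, where $J:=\lfloor1/\eta_0\rfloor$, padding the list with empty entries. For $i\ge1$ put $X_i:=\Phi_{P_i}$ and $n_i:=|P_i|$. Let $X_0$ be the list of the pairs $\Phi_s$ for all the other pieces $s$, and let $n_0$ be their total size.

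The variables $X_0,\ldots,X_J$ are independent given $\Sigma$. Together with $\Sigma$, they determine $\phi:=\phi_T=\phi_{T'}$. If $W$ is any random variable that determines $\Sigma$, then
\begin{equation}\label{almostind}
\sum_iH(X_i\mid W)\le\sum_iH(X_i\mid\Sigma)=H(X\mid\Sigma)\le H(X\mid W)+H(W).
\end{equation}
The next result shows that the decompositions of $T$ and $T'$ into independent parts have an approximate common refinement.

\begin{Proposition}\label{P:array}
There are a random variable $W$ and a random array $Y=(Y_{ij})_{0\le i,j\le J}$ with the following properties.
\begin{itemize}
\item[(a)] $H(W)=o(n)$, and $W$ determines $\Sigma$ and $\Sigma'$.
\item[(b)] Given $W$, the variable $X_i$ and row $i$ of $Y$ determine each other, as do $X_j'$ and column $j$ of $Y$. For $i,j\ge1$, given $W$, the function $g_{P_i}$ determines $X_i$ and the function $g_{P_j'}$ determines $X_j'$.
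\item[(c)] $\sum_{i,j}H(Y_{ij}\mid W)-H(Y\mid W)=o(n)$.
\end{itemize}
\end{Proposition}

\begin{proof}
It suffices to obtain the bounds with $O(\eps n)$ in place of $o(n)$ for each fixed $\eps>0$, where the implied constant may depend on $\eta$ and $\eta_0$. Take $\XX$ from Proposition~\ref{P:list}. Put $\Pi_i:=\Pi(P_i)$ for $i\ge1$, and let $\Pi_0$ be the union of the sets $\Pi(s)$ over the other pieces with $|s|\ge n^{9/10}$.

These lists have at most $n/(\log n)^2$ entries in all. So naming them within any known set of at most $n^2$ primes costs $o(n)$. By \eqref{smallmass}, writing out the pieces smaller than $n^{9/10}$ also costs $o(n)$. Each prime in $\Pi_i$ divides $Z_\XX(T)=Z_\XX(T')$. Applying Proposition~\ref{P:list} to the pieces of both trees, we get
\begin{equation}\label{fromlist}
H(X_i\mid\Pi_i,\Sigma)=O(\eps n),\qquad H(X'\mid\phi,\Sigma')=O(\eps n).
\end{equation}

We now locate the primes of $\Pi_i$ in $T'$. Apply Lemma~\ref{L:top} to a large piece $P_j'$, with $u=\lfloor n^{1/10}\rfloor$. For each $x\in\XX$ we have $\rho(x)=n^{-o(1)}$. So, with probability $1-o(1)$, two consecutive trees among $\tau_1,\ldots,\tau_u$ are null at $x$. Then $P_j'$ has a null limb $S_{j,x}$ with a resonant sibling, and $|P_j'\setminus S_{j,x}|\le u^4$. By Lemma~\ref{L:divide},
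\[
Z_x(T')=Z_x\Big(T'\setminus\bigcup_jS_{j,x}\Big)\prod_jZ_x(S_{j,x}),
\qquad Z_x(S_{j,x})\mid Z_x(P_j').
\]
Let $W_0$ record $\Sigma$, $\Sigma'$ and the trees $P_j'\setminus S_{j,x}$. Put $Z_j':=Z_\XX(P_j')$ for $j\ge1$, and
$Z_0':=\prod_xZ_x(T'\setminus\bigcup_jS_{j,x})$. If some $S_{j,x}$ does not exist, let $W_0$ record $\Sigma$ and all of $T'$ instead, and put $Z_0':=Z_\XX(T')$.

Then $H(W_0)=o(n)$, each $Z_j'$ is determined by $(X_j',W_0)$, and each prime of $\Pi_i$ divides some $Z_j'$. Let $Y_{ij}$ be the set of primes in $\Pi_i$ for which $j$ is the least such index. It can be named among the prime factors of $Z_j'$. It can also be named among the prime factors of the integers $Z_\XX(s)$, for the pieces $s$ recorded in $X_i$. Hence
\[
H(Y_{ij}\mid X_j',W_0)=o(n),\qquad H(Y_{ij}\mid X_i,W_0)=o(n).
\]

Apply (E3) to these bounds, to \eqref{fromlist}, and to Corollary~\ref{C:green} for the large pieces of both trees. This enlarges $W_0$ to a variable $W_1$ with $H(W_1)=O(\eps n)$. Given $W_1$, all the assertions of (b) hold, except possibly that column $j$ determines $X_j'$. Moreover, given $W_1$, the array $Y$ determines $X$, hence $\phi$, and hence $X'$. Conversely, $X'$ determines $Y$. Writing $Y_{\cdot j}$ for column $j$, and using \eqref{almostind} for $T'$, we find
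\begin{align*}
\sum_jH(X_j'\mid Y_{\cdot j},W_1)
&=\sum_j\big(H(X_j'\mid W_1)-H(Y_{\cdot j}\mid W_1)\big)\\
&\le H(X'\mid W_1)+H(W_1)-H(Y\mid W_1)=H(W_1).
\end{align*}
One more use of (E3) gives a variable $W$ satisfying (a) and (b).

For (c), call $\sum_kH(U_k\mid W)-H(U\mid W)$ the {\em dependence} of a family $U=(U_k)$. It is the mean relative entropy of the conditional joint law with respect to the product of its marginals. So it does not increase when each $U_k$ is replaced by a function of $(U_k,W)$. By \eqref{almostind} and (b), the family of rows and the family of columns each have dependence at most $H(W)$. The entries of a single row are functions of distinct columns, so they too have dependence at most $H(W)$. The quantity in (c) is the dependence of the family of rows plus the dependences within the rows. It is therefore at most $(J+2)H(W)$.
\end{proof}

\subsection{Distances from cross-ratios}

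For a non-zero rational function, write $\ord$ for its order of vanishing at $z=\infty$.

\begin{Lemma}\label{L:cross}
Let $v$ and $\tilde v$ be vertices at distance $d\ge0$ in a tree $t$. For $a,b\in\{0,1\}$, let $\phi_{ab}$ be the characteristic polynomial of the tree obtained by joining a rooted tree $s_a$ to $v$, and a rooted tree $\tilde s_b$ to $\tilde v$, by edges. If $g_{s_0}\ne g_{s_1}$ and $g_{\tilde s_0}\ne g_{\tilde s_1}$, then
\[
\ord\Big(\frac{\phi_{00}\phi_{11}}{\phi_{01}\phi_{10}}-1\Big)
=\ord(g_{s_0}-g_{s_1})+\ord(g_{\tilde s_0}-g_{\tilde s_1})+2d+2.
\]
\end{Lemma}

\begin{proof}
Let $G=(z-A)^{-1}$, where $A$ is the adjacency matrix of $t$. The Schur complement formula gives $\phi_{ab}=\phi_t\phi_{s_a}\phi_{\tilde s_b}F_{ab}$, where
\[
F_{ab}=(1-g_{s_a}G_{vv})(1-g_{\tilde s_b}G_{\tilde v\tilde v})-g_{s_a}g_{\tilde s_b}G_{v\tilde v}^2 .
\]
Expanding, we find
\[
F_{00}F_{11}-F_{01}F_{10}=-(g_{s_0}-g_{s_1})(g_{\tilde s_0}-g_{\tilde s_1})G_{v\tilde v}^2.
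\]
At infinity, $F_{ab}\to1$ and $\ord G_{v\tilde v}=d+1$.
\end{proof}

A {\em transversal} is a list of cells $(i_k,j_k)$, $1\le k\le m$, with distinct non-zero rows and distinct non-zero columns. Fix a value $w$ of $W$. A {\em box} on a transversal is a set of $2^m$ arrays, each having positive probability given $W=w$, that is obtained by fixing the entries off the transversal and choosing freely between two distinct values in each of its cells.

Let $v_k$ be the core vertex of $T$ to which $P_{i_k}$ is attached, and let $v_k'$ be the core vertex of $T'$ to which $P_{j_k}'$ is attached. The distances $d_{kl}:=d(v_k,v_l)$ and $d_{kl}':=d'(v_k',v_l')$ are determined by $w$.

\begin{Corollary}\label{C:box}
If a transversal carries a box, then there are numbers $\beta_k$ such that $d_{kl}-d_{kl}'=\beta_k+\beta_l$ for all $k\ne l$.
\end{Corollary}

\begin{proof}
By Proposition~\ref{P:array}(b), each array in the box specifies values of $X$ and $X'$, and these give the same characteristic polynomial. Switching the value in cell $k$ changes only $X_{i_k}$ and $X_{j_k}'$, and it does change both $g_{P_{i_k}}$ and $g_{P_{j_k}'}$. Let $o_k$ and $o_k'$ be the orders of these two changes. They do not depend on the choices in the other cells of the transversal. Vary cells $k$ and $l$, and apply Lemma~\ref{L:cross} in each tree. This gives $o_k+o_l+2d_{kl}=o_k'+o_l'+2d_{kl}'$. Take $\beta_k=(o_k'-o_k)/2$.
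\end{proof}

\subsection{Finding boxes}

Define the {\em weight} of a cell by $r_{ij}:=\iota(Y_{ij}\mid W)$. Call the cell {\em heavy} if $r_{ij}\ge\eta n/J^2$. In what follows, $o(n)$ is understood in probability.

\begin{Lemma}\label{L:weights}
(a) We have $\sum_jr_{ij}\le2n_i+o(n)$ for all $i$, and $\sum_jr_{ij}\ge hn_i-o(n)$ for $i\ge1$. The same bounds hold for columns, with $n_j'$ in place of $n_i$.

\noindent
(b) With probability $1-o(1)$, every transversal of heavy cells carries a box.
\end{Lemma}

\begin{proof}
The negative part of a log-likelihood ratio has mean at most $1$. So Proposition~\ref{P:array}(c) gives
\begin{equation}\label{pointwise}
\sum_{i,j}r_{ij}=\iota(Y\mid W)+o(n),\qquad \sum_jr_{ij}=\iota(X_i\mid W)+o(n),
\end{equation}
and likewise for columns.

(a) Given $W$, the variable $X_i$ takes at most $4^{n_i}$ values, which gives the upper bound. For the lower bound, note that $\iota(X_i\mid W)\ge\iota(g_{P_i}\mid\Sigma)-\iota(W)$. Now use Proposition~\ref{P:rate} and $H(W)=o(n)$.

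(b) Put $\lambda:=\eta/(2^{J+2}J^2)$. Fix $w$ and a transversal with $m\le J$ cells. Let $\nu$ be the product of the conditional laws of the $Y_{ij}$ given $W=w$. Let $\mathcal G$ be the set of arrays $y$ for which every cell of the transversal is heavy and
\[
0<\prob\{Y=y\mid W=w\}\le e^{\lambda n}\nu(y).
\]
By \eqref{pointwise}, the array $Y$ satisfies these inequalities with probability $1-o(1)$. There are boundedly many transversals. So it suffices to find a box whenever $\prob\{Y\in\mathcal G\mid W=w\}\ge1/n$.

In that case $\nu(\mathcal G)\ge e^{-2\lambda n}$. Fix the entries off the transversal so that the corresponding section of $\mathcal G$ has measure at least $e^{-2\lambda n}$. Sample two independent values in each cell of the transversal. By $m$ applications of the Cauchy--Schwarz inequality, all $2^m$ resulting arrays lie in $\mathcal G$ with probability at least
\[
e^{-2^{m+1}\lambda n}\ge e^{-\eta n/(2J^2)}.
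\]
Since the cells are heavy on $\mathcal G$, the probability that this happens and that the two values agree in some cell is at most $me^{-\eta n/J^2}$. This is smaller for large $n$, so a box exists.
\end{proof}

\subsection{Completion of the proof}

Fix $\delta,\eps>0$ and take $\kappa$ from Lemma~\ref{L:balls}. Put $\eta:=h\kappa^2/200$. By \eqref{smallmass}, we can choose $\eta_0$ so small that $\prob\{n_0>\eta n\}\le\eps$. With probability at least $1-4\eps-o(1)$, all of the following hold: the conclusion of Lemma~\ref{L:balls} for both trees; the bounds $n_0,n_0'\le\eta n$; the bound $\eta n$ on the size of both cores; and the conclusions of Lemma~\ref{L:weights}, with every error term at most $\eta n/J$. We work on this event.

A piece has fewer than $\kappa n$ vertices, so it contains no ball of radius $\delta\sqrt n$. Each of its vertices is therefore within $\delta\sqrt n$ of the core vertex to which it is attached.

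In each tree, choose a maximal set of vertices at mutual distances greater than $2\delta\sqrt n$. The balls of radius $\delta\sqrt n$ around them are disjoint, so there are at most $2/\kappa$ balls in the two trees together. We build a transversal of heavy cells greedily. For each ball in $T$ we choose two cells whose row pieces meet that ball. For each ball in $T'$ we choose two cells whose column pieces meet it.

To see that this is possible, consider a ball in $T$; the other case is symmetric. The rows $i\ge1$ whose pieces meet the ball have total weight at least
\[
h(\kappa-2\eta)n-\eta n\ge h\kappa n/2.
\]
Every row and every column has weight at most $3\eta n$. We must avoid column $0$, at most $8/\kappa$ rows and columns that are already used, and the remaining cells that are not heavy. Their total weight is at most
\[
3\eta n+24\eta n/\kappa+\eta n\le28\eta n/\kappa<h\kappa n/2.
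\]
So a suitable cell is always available.

The resulting transversal has at least four cells, and it carries a box. Every vertex of $T$ is within $4\delta\sqrt n$ of $v_l$ for at least two indices $l$, and the same holds in $T'$. Given $k$, choose $l\ne k$ with $d_{kl}\le4\delta\sqrt n$, and let $e$ be any third index. By Corollary~\ref{C:box} and the triangle inequality,
\[
2\beta_k=(d_{kl}+d_{ke}-d_{le})-(d_{kl}'+d_{ke}'-d_{le}')\le2d_{kl}\le8\delta\sqrt n.
\]
Exchanging the roles of the trees gives $\beta_k\ge-4\delta\sqrt n$. Hence $|d_{kl}-d_{kl}'|\le8\delta\sqrt n$ for all $k$ and $l$. Since $\{v_k\}$ and $\{v_k'\}$ are $4\delta\sqrt n$-dense in their trees,
\[
\dGH(T,T')\le12\delta\sqrt n.
\]
As $\delta$ and $\eps$ are arbitrary, part (a) follows.

For part (b), let $D_n$ assign to each spectrum a tree $t$ with that spectrum which minimizes the conditional expectation of $\min(1,n^{-1/2}\dGH(T_n,t))$ given the spectrum. This choice does at least as well as a conditionally independent copy of $T_n$, to which part (a) applies. \qed

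\end{document}
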